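\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amssymb,amsmath}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\EB}{\mathbb{E}_{\mathcal B}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\eps}{\varepsilon}
\newcommand{\ga}{\gamma}
\newcommand{\dt}{\delta}
\newcommand{\lm}{\lambda}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}
\parindent=0pt
\parskip=4pt

\title[Localization for singular kicks]{Localization for the quantum kicked rotor\\ with singular kicks}
\author{Claude}
\date{Autonomous unpublished manuscript}

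\begin{abstract}
We study the quantum kicked rotor when the kick is both large and singular. We prove that, for every kicking period and almost every quasi-momentum, the Floquet operator has pure point spectrum as soon as the kick has slightly more than one derivative in $L^1$. This covers all the cusps $\kappa|x|^a$, $a>0$, at any strength $\kappa$, for which localization was predicted by Garc\'ia-Garc\'ia and Wang. The regularity exponent is optimal and no arithmetic condition is imposed on the period. As an application, the momentum distribution of a kicked particle on the line remains tight for all times, whatever the period and the initial state.
\end{abstract}
\maketitle

\tableofcontents

\section{\bf Introduction}

For a real function $V\in L^1(\T)$, $\T=\R/2\pi\Z$, and parameters $\al\in\R$, $\be\in\T$, the quantum kicked rotor is the evolution
$$
\psi_{t+1}=U_\be\psi_t,\qquad U_\be=e^{i(\al X^2+\be X)}\,e^{-iV(x)},\qquad t\in\Z,
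\qquad\qquad{\bf (R)}
$$
on $L^2(\T)\simeq\ell^2(\Z)$. Here $X=-i\partial_x$ is the momentum, so that $X\dt_n=n\dt_n$ on the Fourier basis $\dt_n=e^{inx}$. Our only assumption on the kick $V$ is that, for some $\eps\in(0,1)$ and $C>0$,
$$
\int_\T|V(x+y)-2V(x)+V(x-y)|\,dx\leq C|y|^{1+\eps}\quad\mbox{for all }y.
\qquad\qquad{\bf (H)}
$$
This is the Besov class $B^{1+\eps}_{1,\infty}$. For suitable $\eps$ it contains any continuous piecewise $C^2$ function and any cusp
\begin{equation}\label{cusp}
V(x)=\kappa|x|^a,\quad x\in[-\pi,\pi],\qquad a>0,\ \kappa\in\R .
\end{equation}

\subsection{The kicked particle and the suppression of diffusion}
We first recall where {\bf (R)} comes from. A particle on the line which is exposed, at intervals $\tau>0$, to short pulses of a $2\pi$-periodic potential obeys
$$
i\partial_s\Psi=-\tfrac12\partial_x^2\Psi+V(x)\sum_{j\in\Z}\dt(s-j\tau)\,\Psi .
$$
Its evolution over one period is
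\begin{equation}\label{line}
\mathcal U=e^{-i\tau {\rm p}^2/2}e^{-iV(x)},\qquad {\rm p}=-i\partial_x\quad\mbox{on }L^2(\R).
\end{equation}
The fractional part $b$ of ${\rm p}$, called the quasi-momentum, is conserved. On the fibre ${\rm p}\in\Z+b$ the operator $\mathcal U$ is, up to a constant phase, $U_\be$ with
\begin{equation}\label{fibre}
\al=-\tau/2,\qquad \be=-\tau b .
\end{equation}

For strong kicks the classical momentum is observed to diffuse. Casati, Chirikov, Izrailev and Ford \cite{CCIF} found numerically that the quantum diffusion stops, and Fishman, Grempel and Prange \cite{FGP} interpreted this as Anderson localization in momentum. Some parameters have to be excluded. For $\be=0$ there is ballistic motion at resonant periods \cite{IS}, and there is continuous spectrum at periods which are very close to resonant \cite{CG,DF}. The first rigorous localization theorem for the quadratic rotor is due to Bourgain, and it implies the following.

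{\bf Theorem A.} (\cite{Bo}) {\it Let $V=\kappa\cos x$. If $\kappa$ is small, then $U_\be$ has pure point spectrum for all $(\al,\be)\in\T^2$ outside a set whose measure tends to $0$ with $\kappa$.}

Very recently Shi and Wen \cite{SW2} obtained localization for the kicked rotor at all couplings. To our knowledge their result concerns analytic kicks; we have not been able to consult the full text, and we use nothing from it.

Singular kicks pose a different problem. For \eqref{cusp} the matrix elements of $e^{-iV}$ decay only like $|n-m|^{-1-a}$, and for $a<1$ the force $V'$ is unbounded. On the basis of numerics and of an analogy with power-law random band matrices, Garc\'ia-Garc\'ia and Wang \cite{GW} predicted power-law localization for all $a>0$, with an Anderson transition at the endpoint $a=0$ (logarithmic singularities); see also \cite{HLLG}. The closest rigorous result we know of is \cite{SW1}, which treats small power-law hopping in the quasi-periodic model associated with a linear kinetic term.

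We prove localization in the whole predicted range.

\begin{theorem}\label{main}
Let $V$ satisfy {\bf (H)} and let $\al\in\R$ be arbitrary.

$(a)$ For almost every $\be\in\T$ the operator $U_\be$ has pure point spectrum.

$(b)$ If $\al/\pi$ is irrational, then
$$
\sup_{t\in\Z}\ \int_\T\ \sum_{|n|\geq R}|\langle\dt_n,U_\be^t\dt_0\rangle|^2\,d\be\leq CR^{-\ga}\qquad\mbox{for all }R\geq1,
$$
where $\ga>0$ depends only on $\eps$, and $C$ depends on $V,\eps,\al$.
\end{theorem}

Observe that the size of $V$ is unrestricted and that Liouville periods are allowed.

\begin{remark}
The theorem is false for $\eps=0$. The sawtooth $V(x)=x$, $x\in(-\pi,\pi)$, satisfies {\bf (H)} with $\eps=0$. In this case $U_\be^t\dt_0$ is a multiple of $\dt_{-t}$, and the spectrum is absolutely continuous for all $\al,\be$. We make no claim about a prescribed value of $\be$, such as $\be=0$, and our exponent $\ga$ is far from optimal.
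\end{remark}

On the line no parameter has to be excluded.

\begin{theorem}\label{particle}
Let $V$ satisfy {\bf (H)}. For every $\tau>0$ and every $\Psi\in L^2(\R)$,
$$
\lim_{R\to\infty}\ \sup_{t\in\Z}\ \|\one_{|{\rm p}|\geq R}\,\mathcal U^t\Psi\|=0 .
$$
\end{theorem}

The proofs are based on the conductance across a cut of $\Z$, which we define as the trace norm of a commutator. It turns out to be a superharmonic function of the spectral parameter. We show that it tends to zero, then that it does so at a power rate, and finally that such a rate implies localization.

Several ingredients are classical. The sum rule of Section \ref{s3} is proved by Herman's subharmonicity trick \cite{He}, applied to $\be$. It is combined with a time-dependent form of Kotani's principle \cite{Ko} that persistent transport in a homogeneous medium is reflectionless. Trace class decoupling goes back to Simon and Spencer \cite{SS}, the link between small conductance and localization to Thouless \cite{Th}, and the counting of resonances scale by scale for long-range hopping to Levitov \cite{Le}.

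The plan is the following. Section \ref{s2} introduces the conductance. In Section \ref{s3} we prove that it vanishes, and in Section \ref{s4} we obtain the rate. Theorem \ref{main} is proved in Section \ref{s5} and Theorem \ref{particle} in Section \ref{s6}. The consequences of {\bf (H)} which we need are derived in Appendix \ref{app}.

\section{\bf Preliminary results}\label{s2}

We fix $V$ and $\al$, and set $K=e^{-iV}$, $\nu=\eps/2$, $p=1/(1-\nu)\in(1,2)$. The operator, trace and Hilbert--Schmidt norms are $\|\cdot\|$, $\|\cdot\|_1$, $\|\cdot\|_2$. We write $\E$ for the mean over $\be\in\T$, and $\langle\cdot\rangle_r$ for the mean over the circle of radius $r$ in the complex plane. Lebesgue measure on $\T$ is normalized. The cut at $l\in\Z$ is given by the projections
$$
P_l=\one_{X>l},\qquad Q_l=1-P_l,\qquad P=P_0,\quad Q=Q_0 .
$$
If $(S\psi)(n)=\psi(n+1)$, then
\begin{equation}\label{cov}
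S^lU_\be S^{-l}=e^{i(\be l+\al l^2)}U_{\be+2\al l},\qquad S^lP_lS^{-l}=P .
\end{equation}
For $|a|<1$ let $b_a(w)=(w-\bar a)/(1-aw)$. If $Z$ is unitary, then so is $b_a(Z)$. With $G=(1-aZ)^{-1}$ we have
\begin{equation}\label{mob}
b_a(Z)=-\bar a+(1-|a|^2)\sum_{t\geq1}a^{t-1}Z^t,\qquad [P_l,b_a(Z)]=(1-|a|^2)\,G[P_l,Z]G .
\end{equation}

\begin{definition}
The conductance of the cut $l$, and the mean conductance at depth $\eta\in(0,1)$, are
$$
h_l(\be,a)=\|[P_l,b_a(U_\be)]\|_1,\qquad q(\be,\eta)=\langle h_0(\be,\cdot)\rangle_{1-\eta}.
$$
\end{definition}

Since $b_a(e^{i\phi}Z)=e^{i\phi}b_{ae^{i\phi}}(Z)$, it follows from \eqref{cov} that
\begin{equation}\label{hcov}
h_l(\be,a)=h_0\big(\be+2\al l,\ ae^{i(\be l+\al l^2)}\big).
\end{equation}
The next lemma is proved in Appendix \ref{app}.

\begin{lemma}\label{loc}
$(i)$ $V\in C^\nu(\T)$, $V'\in L^p(\T)$, and $[P,V]$, $[P,K]$ are trace class.

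$(ii)$ For $s\in[0,1]$ and $L\geq1$ we have $\|[P_l,V]e^{-isV}\one_{|X-l|\geq L}\|_1\leq CL^{-\nu}$.

$(iii)$ If $|a|=1-\eta$, $B=[P_l,b_a(U_\be)]$ and $L\geq1$, then
$$
\|B\one_{|X-l|\geq L}\|_1+\|\one_{|X-l|\geq L}B\|_1\leq C\eta^{-2}L^{-\nu},
$$
$$
|h_0(\be,a)-h_0(\be',a)|\leq C\eta^{-3}|\be-\be'|^\nu .
$$
\end{lemma}

We will use two bounds for resolvents which are uniform up to the unit circle. The second one is the determinant estimate of trace class scattering theory, see \cite{dB,Ya}.

\begin{lemma}\label{res}
Let $\|A\|\leq1$, $G=(1-cA)^{-1}$, and $\|B_1\|_2,\|B_2\|_2\leq1$. Then, averaging over $|c|=r<1$,
$$
(1-r^2)\langle\|B_1G\|_2^2\rangle_r\leq1,\quad (1-r^2)\langle\|GB_2\|_2^2\rangle_r\leq1,\quad
\langle\log^+\|B_1GB_2\|\rangle_r\leq2 .
$$
\end{lemma}

\begin{proof}
The first two bounds follow from the Neumann series and Parseval's identity. For the third, let $B=(B_1^*B_1+B_2B_2^*)^{1/2}$ and $M=BGB$. Then $\|B_1GB_2\|\leq\|M\|$. Since $G+G^*\geq0$, we have $(1+M)^*(1+M)\geq1+M^*M$, and therefore $|\det(1+M)|\geq\max(1,\|M\|)$. In particular $\log|\det(1+M)|$ is harmonic in $c$. Its value at $c=0$ is $\log\det(1+B^2)\leq\Tr B^2\leq2$.
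\end{proof}

We also note that, by \eqref{mob} and Parseval's identity, for any unitary $Z$,
\begin{equation}\label{site}
\big\langle\|(b_c(Z)+\bar c)\dt_n\|^2\big\rangle_r=\big\langle\|(b_c(Z)+\bar c)^*\dt_n\|^2\big\rangle_r=1-r^2 .
\end{equation}

\begin{lemma}\label{super}
The function $h_l(\be,\cdot)$ is continuous and superharmonic in the unit disc. In particular $q(\be,\eta)$ does not increase as $\eta$ decreases, and $q(\be,\eta)\leq\|[P,K]\|_1$.
\end{lemma}

\begin{proof}
Continuity is clear from \eqref{mob}. Let $Z$ be unitary with $[P_l,Z]$ trace class. Write $[P_l,Z]$ as $\|[P_l,Z]\|_1$ times a product of two operators of Hilbert--Schmidt norm one. Then \eqref{mob}, Lemma \ref{res} and the Cauchy--Schwarz inequality give
$$
\big\langle\|[P_l,b_c(Z)]\|_1\big\rangle_r\leq\|[P_l,Z]\|_1 .
$$
We take $Z=b_a(U_\be)$. Up to a constant of modulus one,
\begin{equation}\label{comp}
b_c\circ b_a=b_{a'},\qquad a'=\frac{a+c}{1+\bar ac}.
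\end{equation}
Hence $h_l(\be,a)$ is at least the mean of $h_l(\be,a')$ over $|c|=r$, for every $r<1$. Harmonic functions satisfy the same relation with equality. Thus $h_l(\be,\cdot)-u$ obeys the minimum principle wherever $u$ is harmonic, which is the claim.
\end{proof}

The following consequence allows us to use different cuts for different quasi-energies.

\begin{lemma}\label{spread}
Let $0<2\eta'\leq\eta\leq\frac12$. Suppose that for each $\theta\in\T$ there are $l\in[0,R]$ and $\theta'$ with $|\theta'-\theta|\leq\eta$ and $h_l(\be,(1-\eta)e^{i\theta'})\leq\dt$. Then, with an absolute constant $C$,
$$
q(\be,\eta')\leq C\dt+CR\sqrt{\eta'} .
$$
\end{lemma}

\begin{proof}
Let $r=1-\eta'$, let $l,\theta'$ be as in the statement, and let $J$ be the arc $[\theta'-2\eta,\theta'+2\eta]$. The Poisson kernel of the disc of radius $r$, with pole $(1-\eta)e^{i\theta'}$, is at least $1/(C\eta)$ on $J$. Lemma \ref{super} then gives $\int_Jh_l(\be,re^{i\phi})\,d\phi\leq C\eta\dt$. The circle is covered by $C/\eta$ such arcs. On each of them
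$$
h_0(\be,a)\leq h_l(\be,a)+\sum_{1\leq n\leq R}\|[\one_{X=n},b_a(U_\be)+\bar a]\|_1 .
$$
The last sum does not depend on the arc, and by \eqref{site} its mean over $|a|=r$ is at most $2R\sqrt{2\eta'}$.
\end{proof}

Finally we record that, for $|m|\geq R$, the mean of $1-e^{i\xi m}$ over $|\xi|\leq2/R$ is real and at least $\frac12$. Hence for any sequence $\mu(m)\geq0$,
\begin{equation}\label{tail}
\sum_{|m|\geq R}\mu(m)\leq\sup_{|\xi|\leq2/R}\ \sum_m|e^{i\xi m}-1|^2\mu(m).
\end{equation}

\section{\bf A sum rule and the vanishing of the conductance}\label{s3}

In this section we prove,

\begin{theorem}\label{vanish}
For almost every $\be$ we have $q(\be,\eta)\to0$ as $\eta\to0$.
\end{theorem}

For a finite interval $I\subset\Z$ let $V_I=\one_IV\one_I$ and
\begin{equation}\label{box}
K_I=e^{-iV_I}\one_I,\qquad U_I=e^{i(\al X^2+\be X)}K_I .
\end{equation}
These operators are unitary on $\ell^2(I)$ and vanish on its orthogonal complement. The transmission across the cut $0$ in time $t\geq1$ is
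$$
T_t=QU_\be^{-t}PU_\be^tQ,\qquad 0\leq T_t\leq Q .
$$
The following sum rule limits the number of its eigenvalues which are close to $1$.

\begin{proposition}\label{sumrule}
There is $s_V<\infty$ such that $\displaystyle\sum_{k\geq1}\frac1k\,\E\Tr T_t^k\leq s_V\,t$ for all $t\geq1$.
\end{proposition}

\begin{proof}
We first work on $\ell^2(I)$, $I=[-N,N]$. Put $w=e^{-i\be/2}$, $\be\in[0,4\pi]$, and $D=e^{i\al X^2}w^{1-2X}$. Then $W=DK_I$ equals $U_I$ up to a constant phase. Both $D^{-1}P$ and $DQ$ are polynomials in $w$ which vanish at $w=0$. Let $\mathcal L_w$ be the linear map of $\ell^2(I)^{t+1}$ which sends $(\psi_0,\dots,\psi_t)$ to the vector with components
$$
Q\psi_0+P\psi_t,\qquad (D^{-1}P+Q)\psi_s-(P+DQ)K_I\psi_{s-1},\quad s=1,\dots,t .
$$
For $|w|=1$ the component of index $s$ is the image of $\psi_s-W\psi_{s-1}$ under the unitary map $D^{-1}P+Q$. Taking $\psi_0$ and these differences as variables, we find
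$$
|\det\mathcal L_w|=|\det(Q+PW^t)|=|\det PU_I^tP|,
$$
where the last determinant is taken on the range of $P$. For $w=0$ the components split into $Q\psi_0,\dots,Q\psi_t$, $P\psi_t$ and $-PK_I\psi_0,\dots,-PK_I\psi_{t-1}$. Hence $|\det\mathcal L_0|=|\det PK_IP|^t$. Since $\log|\det\mathcal L_w|$ is subharmonic in $w$,
$$
\E\log|\det PU_I^tP|^2\geq t\log|\det PK_IP|^2 .
$$
For a unitary matrix $Z$ we have $|\det PZP|^2=\det(1-QZ^*PZQ)$. Setting $T_{t,I}=QU_I^{*t}PU_I^tQ$ and $H_I=PK_IQ$, we have proved that
\begin{equation}\label{finsum}
\sum_{k\geq1}\frac1k\,\E\Tr T_{t,I}^k\leq-t\log\det(1-H_I^*H_I).
\end{equation}

Now let $N\to\infty$. Then $V_I\to V$ strongly and $[P,V_I]=\one_I[P,V]\one_I\to[P,V]$ in trace norm. By Duhamel's formula $H_I\to H=PKQ$ in trace norm. The Toeplitz operator $PKP$ is invertible, because its symbol $e^{-iV}$ is continuous, does not vanish and has winding number zero \cite{BS}. Since $HH^*=P-(PKP)(PKP)^*$, we get $\|H\|<1$, and so $s_V:=-\log\det(1-H^*H)<\infty$. As $T_{t,I}\to T_t$ strongly, the claim follows from \eqref{finsum} by Fatou's lemma.
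\end{proof}

Next we show that, on the ballistic scale, the momenta at times $0$ and $t$ almost commute. Let $X_t=U_\be^{-t}XU_\be^t$ and
$$
\mu_t(m)=\E|\langle\dt_{n+m},U_\be^t\dt_n\rangle|^2,
$$
which does not depend on $n$ by \eqref{cov}.

\begin{lemma}\label{commute}
$(i)$ $\sum_{|m|\geq R}\mu_t(m)\leq C(t/R)^p$ for $t,R\geq1$.

$(ii)$ If $f,g\in C_c^\infty(\R)$, then $\E\|[f(X/t),g(X_t/t)]\|_2^2=o(t)$ as $t\to\infty$.
\end{lemma}

\begin{proof}
For $\omega=(\theta,\be)\in\T^2$ put $W=e^{i\theta}U_\be$, and let
\begin{equation}\label{skew}
\Phi(\theta,\be)=(\theta+\be+\al,\be+2\al),\qquad \Phi^l(\theta,\be)=(\theta+\be l+\al l^2,\be+2\al l).
\end{equation}
In this proof $\E$ includes the mean over $\theta$, on which the quantities in the statement do not depend. Let $\mathcal M$ be the von Neumann algebra of bounded measurable families of operators with $SB(\omega)S^{-1}=B(\Phi\omega)$, see \cite{Be}. It contains $W$ and the multiplications by bounded functions of $x$. Since $\Phi$ preserves the measure, $\mathcal T(B)=\E\langle\dt_0,B\dt_0\rangle$ is a tracial state on $\mathcal M$.

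We use the unitarily invariant norms $|B|_s=\mathcal T(|B|^s)^{1/s}$, $1\leq s\leq2$. They reduce to the $L^s$ norms on functions of $x$, and they satisfy
$$
|B|_1\leq|B|_2,\qquad |B|_2^2\leq\|B\|^{2-s}|B|_s^s,\qquad |B|_2^2=\E\|B\dt_n\|^2\quad(n\in\Z).
$$
The maps $\sigma_\xi(B)=e^{i\xi X}Be^{-i\xi X}$ preserve $\mathcal M$ and these norms. By dominated convergence, $|\sigma_\xi(B)-B|_2\to0$ as $\xi\to0$ for each fixed $B$. The unitaries $\Gamma_t(\xi)=W^{-t}\sigma_\xi(W^t)$ satisfy
\begin{equation}\label{cocycle}
\Gamma_1(\xi)=e^{i(V(x)-V(x+\xi))},\qquad \Gamma_{t+s}=(W^{-s}\Gamma_tW^s)\Gamma_s,\qquad e^{i\xi X_t}=\Gamma_t(\xi)e^{i\xi X}.
\end{equation}

{\bf STEP 1:} By \eqref{cocycle} we have $|\Gamma_t(\xi)-1|_p\leq t|\xi|\,\|V'\|_{L^p}$. Therefore
$$
\sum_m|e^{i\xi m}-1|^2\mu_t(m)=|\Gamma_t(\xi)-1|_2^2\leq C(t|\xi|)^p,
$$
and $(i)$ follows from \eqref{tail}.

{\bf STEP 2:} We claim that, for fixed $\zeta,\zeta'\in\R$,
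\begin{equation}\label{Rt}
R_t(\zeta,\zeta'):=\sigma_{\zeta'/t}\big(\Gamma_t(\zeta/t)\big)-\Gamma_t(\zeta/t)\to0\quad\mbox{in }|\cdot|_2 .
\end{equation}
Given $\dt>0$, choose a bounded real function $F(x)$ with $\|F+V'\|_{L^1}\leq\dt$. For small $\xi$ we then have $|\Gamma_1(\xi)-e^{i\xi F}|_1\leq2\dt|\xi|$. By the mean ergodic theorem, the averages $F_k=\frac1k\sum_{s=0}^{k-1}W^{-s}FW^s$ converge in $|\cdot|_2$. They are uniformly bounded, so the limit $v$ lies in $\mathcal M$; it is self-adjoint and commutes with $W$. Fix $k$ with $|F_k-v|_2\leq\dt$. By \eqref{cocycle},
$$
|\Gamma_k(\xi)-e^{ik\xi v}|_1\leq3\dt k|\xi|+O(\xi^2)\leq4\dt k|\xi|
$$
for small $\xi$. Splitting $t$ into blocks of length $k$ and a remainder, we get
$$
|\Gamma_t(\xi)-e^{it\xi v}|_1\leq4\dt t|\xi|+O(\xi),
$$
where the last term is uniform in $t$. We take $\xi=\zeta/t$. Since $e^{i\zeta v}$ does not depend on $t$, it follows that $\limsup_t|R_t(\zeta,\zeta')|_1\leq8\dt|\zeta|$. As $\dt$ is arbitrary and $\|R_t\|\leq2$, this proves \eqref{Rt}.

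{\bf STEP 3:} Write $f(y)=\int\hat f(\zeta)e^{i\zeta y}d\zeta$, and similarly for $g$. By \eqref{cocycle},
$$
[f(X/t),g(X_t/t)]=\int Y_t(u)e^{iuX/t}du,\quad Y_t(u)=\int\hat f(u-\zeta)\hat g(\zeta)R_t(\zeta,u-\zeta)\,d\zeta .
$$
We apply this operator to each $\dt_n$, split the $u$-integral into unit intervals, and use Parseval's identity on each of them. This gives
\begin{align*}
\big(\E\|[f(X/t),g(X_t/t)]\|_2^2\big)^{\frac12}&=\Big(\sum_n\Big|\int Y_t(u)e^{iun/t}du\Big|_2^2\Big)^{\frac12}\\
&\leq\sqrt{2\pi t}\ \sum_{j\in\Z}\Big(\int_j^{j+1}|Y_t(u)|_2^2\,du\Big)^{\frac12}.
\end{align*}
Since $|Y_t|_2\leq2|\hat f|*|\hat g|$, which decays rapidly, the last sum tends to $0$ by \eqref{Rt} and dominated convergence.
\end{proof}

\begin{proof}[The Proof of Theorem \ref{vanish}]
Fix $\Lambda>1$ and choose $f\in C_c^\infty(-\infty,0)$, $g\in C_c^\infty(0,\infty)$ with values in $[0,1]$, such that $f(-y)=g(y)=1$ for $y\in[1/\Lambda,\Lambda]$. Put $\Pi=f(X/t)g(X_t/t)$. Then $Q\Pi=\Pi$ and $\one_{X_t\leq0}\,g(X_t/t)=0$. Hence, by Lemma \ref{commute} $(ii)$,
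$$
\E\Tr\Pi^*(Q-T_t)\Pi=\E\|\one_{X_t\leq0}\Pi\|_2^2\leq\E\|[f(X/t),g(X_t/t)]\|_2^2=o(t).
$$
Since $\|\Pi\|\leq1$ and $T_t^k\geq Q-k(Q-T_t)$, we have $\E\Tr T_t^k\geq\E\|\Pi\|_2^2-o(t)$ for each fixed $k$. By Proposition \ref{sumrule} and the divergence of $\sum1/k$, we conclude that $\E\|\Pi\|_2^2=o(t)$.

Now $\|PU_\be^tQ\|_2^2$ is the sum of $|\langle\dt_{n'},U_\be^t\dt_n\rangle|^2$ over $n\leq0<n'$. The pairs with $|n|,n'\in[t/\Lambda,\Lambda t]$ contribute at most $\|\Pi\|_2^2$. Those with $|n|<t/\Lambda$ or $n'<t/\Lambda$ contribute at most $2t/\Lambda+1$. All the others have $n'-n>\Lambda t$, and by Lemma \ref{commute} $(i)$ their mean contribution is at most $\sum_{m>\Lambda t}m\mu_t(m)\leq C\Lambda^{1-p}t$. As $\Lambda$ is arbitrary, $\E\|PU_\be^tQ\|_2^2=o(t)$. Moreover, by telescoping and Duhamel's formula,
$$
\|PU_\be^tQ\|_2^2-\|QU_\be^tP\|_2^2=\Tr(U_\be^{-t}PU_\be^t-P)=t\Tr(K^*PK-P)=it\Tr[V,P]=0 .
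$$
Thus $\E\|[P,U_\be^t]\|_2^2=o(t)$. By \eqref{mob},
\begin{equation}\label{pars}
\big\langle\|[P,b_a(U_\be)]\|_2^2\big\rangle_r=(1-r^2)^2\sum_{t\geq1}r^{2t-2}\|[P,U_\be^t]\|_2^2,
\end{equation}
so the mean over $\be$ of \eqref{pars} tends to $0$ as $r\to1$.

To pass to the trace norm, fix $\dt>0$ and write $[P,K]$ as an operator of finite rank $k$ plus one of trace norm at most $\dt$. By \eqref{mob} and Lemma \ref{res}, $[P,b_a(U_\be)]$ is an operator of rank at most $k$ plus a remainder $B$ with $\langle\|B\|_1\rangle_r\leq\dt$. We estimate its first $k$ singular values by the Hilbert--Schmidt norm, and the sum of the others by $\|B\|_1$. Then
$$
h_0(\be,a)\leq\sqrt k\,\|[P,b_a(U_\be)]\|_2+\|B\|_1 .
$$
Therefore $\limsup_{\eta\to0}\E q(\cdot,\eta)\leq\dt$. The theorem follows because $q$ is monotone in $\eta$.
\end{proof}

\section{\bf A power bound for the conductance}\label{s4}

Theorem \ref{vanish} comes with no rate. To obtain one, we show that the conductances of distant cuts multiply at some value of the spectral parameter. Let $A=e^{37}$.

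\begin{lemma}\label{series}
Let $Z$ be unitary on $\ell^2(\Z)$, let $0\leq l_1<\dots<l_k$, and suppose that
$$
\|[P_{l_j},Z]\|_1\leq\rho\leq1\quad(j\geq1),\qquad \|P_{l_j}ZQ_{l_{j-1}}\|_1+\|Q_{l_{j-1}}ZP_{l_j}\|_1\leq\dt\quad(j\geq2).
$$
Then for each $\lm\in(0,1)$ there is $c$ with $|c|=1-\lm$ and
$$
\|[P,b_c(Z)]\|_1\leq A^k(\rho^k+\dt)+9\,l_k\sqrt\lm .
$$
\end{lemma}

\begin{proof}
Let $r=1-\lm=|c|$ and set
$$
G=(1-cZ)^{-1},\quad G_j=(1-cP_{l_j}ZP_{l_j})^{-1},\quad H_j=P_{l_j}ZQ_{l_j}.
$$
Let also $E_1=H_1$, and $E_j=P_{l_j}ZQ_{l_{j-1}}$ for $j\geq2$. From $P_{l_j}(1-cZ)GQ_{l_1}=0$ we get $P_{l_j}GQ_{l_1}=cG_jH_jGQ_{l_1}$. For $j\geq2$ we also have $H_j=H_jP_{l_{j-1}}+E_j$. Iterating these two identities, and using \eqref{mob}, we find
\begin{equation}\label{chain}
P_{l_k}b_c(Z)Q_{l_1}=(1-r^2)\sum_{j=1}^kc^{k-j}\,(G_kH_k)\cdots(G_{j+1}H_{j+1})\,G_jE_j\,GQ_{l_1}.
\end{equation}

Write each $H_j$ and each $E_j$, once and for all, as its trace norm times a product of two operators of Hilbert--Schmidt norm one. The trace norm of each term of \eqref{chain} is then bounded by $\rho^k+\dt$ times a product of distinct factors of the forms
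$$
\sqrt{1-r^2}\,\|G_kB\|_2,\qquad\|B'G_iB\|,\qquad\sqrt{1-r^2}\,\|B'G\|_2,
$$
where $B,B'$ do not depend on $c$ and $\|B\|_2=\|B'\|_2=1$. At most $3k$ different factors occur in the whole sum. The same argument, applied to $Z^*$ and $\bar c$, treats $Q_{l_1}b_c(Z)P_{l_k}$ with $3k$ further factors. Let $\Theta(c)$ be the product of $\max(1,\cdot)$ over all these factors. Since $Q\leq Q_{l_1}$, we have
$$
\|P_{l_k}b_c(Z)Q\|_1+\|Qb_c(Z)P_{l_k}\|_1\leq2k\,\Theta(c)(\rho^k+\dt),
$$
while $\langle\log\Theta\rangle_r\leq12k$ by Lemma \ref{res}.

Finally $[P,b_c(Z)]=Pb_c(Z)Q-Qb_c(Z)P$ and $P=P_{l_k}+\one_{0<X\leq l_k}$. The sites $0<n\leq l_k$ contribute to the trace norm at most
$$
\Xi(c)=\sum_{0<n\leq l_k}\big(\|(b_c(Z)+\bar c)\dt_n\|+\|(b_c(Z)+\bar c)^*\dt_n\|\big),
$$
and $\langle\Xi\rangle_r\leq3l_k\sqrt\lm$ by \eqref{site}. By Markov's inequality there is $c$ with both $\log\Theta(c)\leq36k$ and $\Xi(c)\leq9l_k\sqrt\lm$. Since $2k\leq e^k$, the lemma follows.
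\end{proof}

For $\eta_0\in(0,\frac12)$ we define
$$
\mathcal B=\mathcal B(\eta_0)=\Big\{\be\in\T:\ q(\be+2\al l,\eta_0)\leq\tfrac12A^{-2}\ \mbox{ for all }l\in\Z\Big\}.
$$
This set is invariant under $\be\mapsto\be+2\al$.

\begin{lemma}\label{start}
The measure of $\mathcal B(\eta_0)$ tends to $1$ as $\eta_0\to0$. If $\al/\pi$ is irrational, then $\mathcal B(\eta_0)=\T$ for small $\eta_0$.
\end{lemma}

\begin{proof}
If $\al/\pi$ is rational, the definition involves only finitely many conditions and Theorem \ref{vanish} applies directly.

Let $\al/\pi$ be irrational and let $\dt>0$. By Theorem \ref{vanish} and the continuity of $h_0$, there are $\eta\leq\frac12$ and a nonempty open set $\mathcal O\subset\T^2$ such that $h_0(\be,(1-\eta)e^{i\theta})\leq\dt$ for $(\theta,\be)\in\mathcal O$. The skew-shift \eqref{skew} is minimal \cite{Fu}. Hence there is $R$ such that every orbit visits $\mathcal O$ at some time $l\in[0,R]$. By \eqref{hcov} and Lemma \ref{spread}, $q(\be,\eta_0)\leq C\dt+CR\sqrt{\eta_0}$ for all $\be$ and all $\eta_0\leq\eta/2$. It suffices to choose first $\dt$ and then $\eta_0$.
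\end{proof}

From now on $\eta_0$ is fixed, constants may depend on it, and $\EB(\cdot)=\E(\one_{\mathcal B}\,\cdot)$. The exponents $\ga_1,\ga_2\in(0,1)$ below depend only on $\eps$.

\begin{theorem}\label{power}
We have $\EB\,q(\cdot,\eta)\leq C\eta^{\ga_1}$ for all $\eta\in(0,1)$.
\end{theorem}

\begin{proof}
Let $L$ be a large integer and let $k=\lfloor\nu\log L/(2\log A)\rfloor$, so that $A^k\leq L^{\nu/2}\leq A^{k+1}$ and $2k\leq L$.

{\bf STEP 1:} We claim that for each $\be\in\mathcal B$ there is $a'$ with
\begin{equation}\label{onepoint}
C^{-1}L^{-6}\leq1-|a'|\leq CL^{-6},\qquad h_0(\be,a')\leq CL^{-\nu/2}.
\end{equation}
By \eqref{hcov} and the definition of $\mathcal B$, there is $a$ with $|a|=1-\eta_0$ and $\sum_{j=1}^{2k}h_{jL}(\be,a)\leq kA^{-2}$. Hence $h_l(\be,a)\leq A^{-2}$ for at least $k$ of the cuts $l=L,2L,\dots,2kL$. We apply Lemma \ref{series} to $k$ of these cuts and to $Z=b_a(U_\be)$, with $\rho=A^{-2}$ and $\lm=L^{-6}$. Since
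$$
P_{l_j}ZQ_{l_{j-1}}=[P_{l_j},Z]Q_{l_{j-1}},\qquad Q_{l_{j-1}}ZP_{l_j}=-Q_{l_{j-1}}[P_{l_j},Z],
$$
Lemma \ref{loc} $(iii)$ allows us to take $\dt=CL^{-\nu}$. We obtain $c$ such that
$$
\|[P,b_c(Z)]\|_1\leq A^{-k}+CA^kL^{-\nu}+9L^{-1}\leq CL^{-\nu/2}.
$$
The point $a'$ given by \eqref{comp} satisfies \eqref{onepoint}, because $1-|a'|^2=(1-|a|^2)(1-|c|^2)|1+\bar ac|^{-2}$.

{\bf STEP 2:} We now move $a'$ around the circle by changing the cut. By Dirichlet's theorem there is an integer $1\leq m_0\leq CL^{16+19/\nu}$ with $\dist(2\al m_0,2\pi\Z)\leq L^{-16-19/\nu}$. Let
$$
\mathcal S=\{jm_0:1\leq j\leq L^{16}\},\qquad \phi_m=\be m+\al m^2 .
$$
Then $\mathcal S\subset[1,CL^\varkappa]$ with $\varkappa=32+19/\nu$. For $m\in\mathcal S$, by \eqref{hcov}, \eqref{onepoint} and Lemma \ref{loc} $(iii)$,
\begin{equation}\label{many}
h_m(\be,a'e^{-i\phi_m})=h_0(\be+2\al m,a')\leq CL^{-\nu/2}+CL^{18}L^{-19}\leq CL^{-\nu/2}.
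\end{equation}

Call $\be$ exceptional if the points $\phi_m$, $m\in\mathcal S$, miss some arc of length $L^{-7}$. Let $\chi$ be the tent function of height one supported on the arc of this length centred at $0$. Its Fourier coefficients are nonnegative, their sum is $1$, and $\hat\chi(0)=L^{-7}/(4\pi)$. If $\be$ is exceptional, a translate of $\chi$ vanishes at all the $\phi_m$, whence
$$
L^{16}\hat\chi(0)\leq\sum_{j\neq0}\hat\chi(j)\Big|\sum_{m\in\mathcal S}e^{ij\phi_m}\Big| .
$$
By orthogonality in $\be$, the mean of the right hand side is at most $L^8$. So the exceptional set has measure at most $4\pi/L$.

If $\be\in\mathcal B$ is not exceptional, then \eqref{many} shows that Lemma \ref{spread} applies at depth $1-|a'|\geq L^{-7}$, with $R=CL^\varkappa$. We get $q(\be,\eta)\leq CL^{-\nu/2}$ for $\eta\leq L^{-2\varkappa-2}$. Since $q$ is bounded, the theorem follows with $\ga_1=\nu/(4\varkappa+4)$.
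\end{proof}

\section{\bf Localization}\label{s5}

In this section we prove Theorem \ref{main}. Let
$$
\pi_t(m)=\EB|\langle\dt_{n+m},U_\be^t\dt_n\rangle|^2,\qquad N(t)=\sum_m|m|\pi_t(m)=\EB\|[P,U_\be^t]\|_2^2 .
$$
Here $\pi_t$ does not depend on $n$, because $\mathcal B$ is invariant. The commutator of a projection and a unitary has norm at most one, so $\|[P,b_a(U_\be)]\|_2^2\leq h_0(\be,a)$. Thus \eqref{pars} with $r=1-\frac1{2t}$ and Theorem \ref{power} give
\begin{equation}\label{sub}
\sum_{s=0}^tN(s)\leq Ct^{2-\ga_1}.
\end{equation}
We first deduce that cutting out an interval, as in \eqref{box}, affects much fewer than $t$ states up to time $t$.

\begin{lemma}\label{decouple}
For every finite interval $I$ and every $t\geq1$, $\EB\|\one_IU_\be^t-U_I^t\|_1\leq Ct^{1-\ga_2}$.
\end{lemma}

\begin{proof}
Let $I=(l,l']$, $\Delta=\one_IU_\be^t-U_I^t$ and $B=\one_IU_\be-U_I$. Then
$$
\Delta=\sum_{s=0}^{t-1}U_I^{t-1-s}BU_\be^s,\qquad
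\one_IK-K_I=-i\int_0^1e^{-i(1-u)V_I}\one_I[P_l-P_{l'},V]e^{-iuV}du .
$$
Set $L=t^{\ga_1/4}$ and $R=2t^{1-\ga_1/2}\geq2L$, and let $\Pi$ be the projection on the sites at distance more than $R$ from both $l$ and $l'$. Since $1-\Pi$ has rank at most $CR$, we have $\|\Delta(1-\Pi)\|_1\leq CR$. By Lemma \ref{loc} $(i)$ and $(ii)$,
$$
\|BU_\be^s\Pi\|_1\leq CL^{-\nu}+C\sum_{e\in\{l,l'\}}\|\one_{|X-e|<L}U_\be^s\Pi\|_2 .
$$
Moreover $\EB\|\one_{|X-e|<L}U_\be^s\Pi\|_2^2\leq CL\,N(s)/R$. Summing over $s$, by the Cauchy--Schwarz inequality and \eqref{sub} we obtain
$$
\EB\|\Delta\|_1\leq C\Big(R+tL^{-\nu}+t\big(Lt^{1-\ga_1}/R\big)^{1/2}\Big)\leq Ct^{1-\ga_2},\qquad\ga_2=\nu\ga_1/4 .\qedhere
$$
\end{proof}

The next lemma counts the resonances between two adjacent intervals.

\begin{lemma}\label{pairs}
Let $I_1,I_2$ be disjoint intervals of $d$ sites each, and let $M\geq1$ be an integer. Let $\mathcal N$ be the number of pairs of eigenvalues $z$ of $U_{I_1}$ on $\ell^2(I_1)$ and $z'$ of $U_{I_2}$ on $\ell^2(I_2)$, counted with multiplicity, such that $|z-z'|\leq2/M$. Then $\E\mathcal N\leq Cd^2/M$.
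\end{lemma}

\begin{proof}
If $|w|=1$ and $|w-1|\leq2/M$, then $|\frac1M\sum_{s=0}^{M-1}w^s|\geq2/\pi$. Summing the squares over all $w=z'\bar z$, we find
$$
\mathcal N\leq\frac{\pi^2}{4M}\Big(d^2+2\,{\rm Re}\sum_{t=1}^{M-1}\Big(1-\frac tM\Big)\Tr U_{I_2}^t\ \overline{\Tr U_{I_1}^t}\Big).
$$
As a function of $\be$, $\Tr U_I^t$ is a trigonometric polynomial with frequencies in $[t\min I,t\max I]$. For $I_1$ and $I_2$ these ranges are disjoint, so all the terms with $t\geq1$ have mean zero.
\end{proof}

\begin{proof}[The Proof of Theorem \ref{main}]
The idea is to show that a slowly varying function of $X$ is close to a function of $U_I$, on arbitrarily long intervals $I$, and is therefore almost conserved.

Fix $0<|\xi|\leq2$ and let $Y$ be either $\cos(\xi X)$ or $\sin(\xi X)$. For $k\geq0$ put
$$
d_k=2^k\lceil|\xi|^{-1/2}\rceil,\qquad M_k=\lceil d_k^{1+\ga_2/2}\rceil .
$$
Let $\mathcal F_k$ be the set of $M_k$-Lipschitz functions from the unit circle, with the Euclidean distance, to $[-1,1]$. For an interval $I$ of $d_k$ sites we define, working on $\ell^2(I)$,
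$$
e(I)=\min_{F\in\mathcal F_k}\|Y-F(U_I)\|_2,\qquad
\epsilon_k=\sup_{|I|=d_k}\big(\EB\,e(I)^2/d_k\big)^{1/2}.
$$
Taking $F$ constant shows that $\epsilon_0\leq|\xi|d_0\leq C|\xi|^{1/2}$.

{\bf STEP 1:} We claim that
\begin{equation}\label{rec}
\epsilon_{k+1}\leq\epsilon_k+Cd_k^{-\ga_2/4}.
\end{equation}
Split an interval $I$ of $d_{k+1}$ sites into halves $I_1,I_2$. Let $F_1,F_2\in\mathcal F_k$ be minimizers for $I_1,I_2$, and set $M=M_k$ and $U'=U_{I_1}\oplus U_{I_2}$. Define $F=F_1$ at the eigenvalues of $U_{I_1}$, and $F=F_2$ at those eigenvalues of $U_{I_2}$ whose distance from the spectrum of $U_{I_1}$ exceeds $2/M$. This function is $M$-Lipschitz on its domain. By McShane's extension and truncation it extends to an element $F$ of $\mathcal F_k\subset\mathcal F_{k+1}$. With $\mathcal N$ as in Lemma \ref{pairs},
\begin{equation}\label{glue}
\|Y-F(U')\|_2\leq\big(e(I_1)^2+e(I_2)^2\big)^{1/2}+2\sqrt{\mathcal N}.
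\end{equation}

Let $(z_i,u_i)$ and $(z_j',u_j')$ be the eigenvalues and orthonormal eigenvectors of $U_I$ and $U'$. For any function $f$ on the circle,
$$
\|f(U_I)-f(U')\|_2^2=\sum_{i,j}|f(z_i)-f(z_j')|^2|\langle u_i,u_j'\rangle|^2 .
$$
We also have the elementary bound
$$
|F(z)-F(z')|^2\leq\min(4,M^2|z-z'|^2)\leq\frac CM\sum_{t=1}^M|z^t-z'^t|^2 .
$$
Therefore
\begin{equation}\label{lip}
\|F(U_I)-F(U')\|_2^2\leq\frac CM\sum_{t=1}^M\|U_I^t-U'^t\|_2^2\leq\frac{2C}M\sum_{t=1}^M\|U_I^t-U'^t\|_1 .
\end{equation}
The right hand side does not involve $F$. Since $\one_I=\one_{I_1}+\one_{I_2}$, three applications of Lemma \ref{decouple} bound its $\EB$-mean by $CM^{1-\ga_2}$. From \eqref{glue}, \eqref{lip}, Lemma \ref{pairs} and Minkowski's inequality we get
$$
\epsilon_{k+1}\leq\epsilon_k+C(d_k/M)^{1/2}+C(M^{1-\ga_2}/d_k)^{1/2}.
$$
This is \eqref{rec}, because $(1+\frac{\ga_2}2)(1-\ga_2)\leq1-\frac{\ga_2}2$. Summing over $k$, we conclude that
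\begin{equation}\label{allk}
\sup_k\epsilon_k\leq C|\xi|^{\ga_2/8}.
\end{equation}

{\bf STEP 2:} Fix $t\geq1$ and an interval $I$ of $d_k$ sites. Since $F(U_I)$ commutes with $U_I^t$,
$$
\|[Y,\one_IU_\be^t]\|_2\leq2e(I)+2\|\one_IU_\be^t-U_I^t\|_2 .
$$
We use this for both choices of $Y$, together with \eqref{allk} and Lemma \ref{decouple}. It follows that
$$
d_k\sum_m|e^{i\xi m}-1|^2\pi_t(m)=\EB\|[e^{i\xi X},\one_IU_\be^t]\|_2^2\leq Cd_k|\xi|^{\ga_2/4}+Ct .
$$
We divide by $d_k$ and let $k\to\infty$. By \eqref{tail}, and since $\pi_{-t}(m)=\pi_t(-m)$,
\begin{equation}\label{final}
\sup_{t\in\Z}\ \sum_{|m|\geq R}\pi_t(m)\leq CR^{-\ga},\qquad\ga=\ga_2/4 .
\end{equation}
If $\al/\pi$ is irrational, we can take $\mathcal B=\T$ by Lemma \ref{start}, and this proves $(b)$.

For $(a)$, let $\Pi^c_\be$ be the projection on the continuous subspace of $U_\be$. By the RAGE theorem for unitary operators \cite{EV},
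$$
\|\Pi_\be^c\dt_n\|^2=\lim_{R\to\infty}\ \lim_{M\to\infty}\frac1M\sum_{t=1}^M\|\one_{|X-n|\geq R}\,U_\be^t\dt_n\|^2 .
$$
Bounded convergence and \eqref{final} give $\EB\|\Pi_\be^c\dt_n\|^2=0$ for every $n$. Hence $U_\be$ has pure point spectrum for almost every $\be\in\mathcal B(\eta_0)$. Letting $\eta_0\to0$ and using Lemma \ref{start}, we obtain $(a)$.
\end{proof}

\section{\bf Applications: the kicked particle on the line}\label{s6}

\begin{proof}[The Proof of Theorem \ref{particle}]
Let $\psi_b(n)=\hat\Psi(n+b)$ for $b\in[0,1)$, where $\hat\Psi$ is the unitary Fourier transform of $\Psi$. Then $\|\Psi\|^2=\int_0^1\|\psi_b\|^2db$. By \eqref{line} and \eqref{fibre}, with $\al=-\tau/2$,
$$
\sup_t\|\one_{|{\rm p}|\geq R}\,\mathcal U^t\Psi\|^2\leq\int_0^1\sup_t\|\one_{|X|\geq R-1}U_{-\tau b}^t\psi_b\|^2\,db .
$$
Since $\tau\neq0$, Theorem \ref{main} $(a)$ shows that $U_{-\tau b}$ has pure point spectrum for almost every $b$. For such $b$ we can approximate $\psi_b$ by finite sums of eigenvectors, so its orbit is relatively compact in $\ell^2(\Z)$. The integrand therefore tends to $0$ as $R\to\infty$. It is bounded by $\|\psi_b\|^2$, and dominated convergence concludes the proof.
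\end{proof}

\appendix

\section{Trace class estimates}\label{app}

We prove Lemma \ref{loc}. The first part is the elementary half of Peller's description of trace class Hankel operators \cite{Pe}. By \eqref{cov} we may assume $l=0$.

By {\bf (H)} and Jackson's theorem, $V=\sum_{j\geq0}v_j$, where $v_j$ is a trigonometric polynomial of degree at most $2^j$ and $\|v_j\|_{L^1}\leq C2^{-j(1+\eps)}$. Bernstein's inequalities give
$$
\|v_j\|_{C^\nu}+\|v_j'\|_{L^p}\leq C2^{-j(\eps-\nu)}=C2^{-j\nu}.
$$
Hence $V\in C^\nu$, after a modification on a null set, and $V'\in L^p$.

For a trace class operator $B$ let
$$
[\![B]\!]=\|B\|_1+\sup_{\xi\neq0}|\xi|^{-\nu}\big(\|(e^{i\xi X}-1)B\|_1+\|B(e^{i\xi X}-1)\|_1\big).
$$
Averaging over $|\xi|\leq2/L$, as in \eqref{tail}, we find
\begin{equation}\label{A1}
\|\one_{|X|\geq L}B\|_1+\|B\one_{|X|\geq L}\|_1\leq CL^{-\nu}[\![B]\!].
\end{equation}
If $Z$ is unitary and $\|[e^{i\xi X},Z]\|\leq M|\xi|^\nu$ for all $\xi$, then
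\begin{equation}\label{A2}
[\![ZB]\!],\ [\![BZ]\!]\ \leq\ [\![B]\!]+M\|B\|_1 .
\end{equation}
This applies with $M=0$ to functions of $X$. Since $e^{i\xi X}$ is the translation by $\xi$ and $V\in C^\nu$, it also applies with $M=C$ to $e^{-isV}$, $s\in[0,1]$.

Let $\Pi_j=\one_{|X|\leq2^j}$. The operator $\Pi_jv_j\Pi_j$ is the integral of $v_j(x)$ against rank one operators of norm $2^{j+1}+1$, so its trace norm is at most $C2^{-j\eps}$. Moreover $[P,v_j]=[P,\Pi_jv_j\Pi_j]$ and $\|(e^{i\xi X}-1)\Pi_j\|\leq2(2^j|\xi|)^\nu$. Hence $[\![\,[P,v_j]\,]\!]\leq C2^{-j\nu}$, and so $[\![\,[P,V]\,]\!]<\infty$. By \eqref{A2} and the formula
$$
[P,K]=-i\int_0^1e^{-i(1-s)V}[P,V]e^{-isV}ds,
$$
we also have $[\![\,[P,K]\,]\!]<\infty$. This proves $(i)$, and $(ii)$ follows from \eqref{A1} and \eqref{A2}.

Let $D_\be=e^{i(\al X^2+\be X)}$. Then $[P,U_\be^t]$ is the sum of the $t$ products obtained from $(D_\be K)^t$ by replacing one factor $K$ with $[P,K]$. By \eqref{A2},
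$$
[\![\,[P,U_\be^t]\,]\!]\leq Ct^2 .
$$
In each of these products we change the $t$ factors $D_\be$ into $D_{\be'}$, one at a time. Up to a unitary factor, each change produces a term $(e^{i(\be-\be')X}-1)B$ or $B(e^{i(\be-\be')X}-1)$ with $[\![B]\!]\leq Ct$. Therefore
$$
\|[P,U_\be^t]-[P,U_{\be'}^t]\|_1\leq Ct^3|\be-\be'|^\nu .
$$
Inserting the last two bounds in the series \eqref{mob}, and using \eqref{A1}, we obtain $(iii)$. \qed

\begin{thebibliography}{99}

\bibitem{Be} J. Bellissard, \emph{K-theory of C*-algebras in solid state physics}, Lecture Notes in Phys. 257, Springer, 1986, 99--156.

\bibitem{BS} A. B\"ottcher, B. Silbermann, \emph{Analysis of Toeplitz operators}, 2nd ed., Springer, 2006.

\bibitem{Bo} J. Bourgain, \emph{Estimates on Green's functions, localization and the quantum kicked rotor model}, Ann. of Math. 156 (2002), 249--294.

\bibitem{dB} L. de Branges, \emph{Perturbations of self-adjoint transformations}, Amer. J. Math. 84 (1962), 543--560.

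\bibitem{CCIF} G. Casati, B. V. Chirikov, F. M. Izrailev, J. Ford, \emph{Stochastic behavior of a quantum pendulum under a periodic perturbation}, Lecture Notes in Phys. 93, Springer, 1979, 334--352.

\bibitem{CG} G. Casati, I. Guarneri, \emph{Non-recurrent behaviour in quantum dynamics}, Comm. Math. Phys. 95 (1984), 121--127.

\bibitem{DF} S. De Bi\`evre, G. Forni, \emph{Transport properties of kicked and quasiperiodic Hamiltonians}, J. Stat. Phys. 90 (1998), 1201--1223.

\bibitem{EV} V. Enss, K. Veseli\'c, \emph{Bound states and propagating states for time-dependent Hamiltonians}, Ann. Inst. H. Poincar\'e A 39 (1983), 159--191.

\bibitem{FGP} S. Fishman, D. R. Grempel, R. E. Prange, \emph{Chaos, quantum recurrences, and Anderson localization}, Phys. Rev. Lett. 49 (1982), 509--512.

\bibitem{Fu} H. Furstenberg, \emph{Strict ergodicity and transformation of the torus}, Amer. J. Math. 83 (1961), 573--601.

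\bibitem{GW} A. M. Garc\'ia-Garc\'ia, J. Wang, \emph{Anderson transition in quantum chaos}, Phys. Rev. Lett. 94 (2005), 244102.

\bibitem{He} M. Herman, \emph{Une m\'ethode pour minorer les exposants de Lyapounov et quelques exemples montrant le caract\`ere local d'un th\'eor\`eme d'Arnold et de Moser sur le tore de dimension 2}, Comment. Math. Helv. 58 (1983), 453--502.

\bibitem{HLLG} B. Hu, B. Li, J. Liu, Y. Gu, \emph{Quantum chaos of a kicked particle in an infinite potential well}, Phys. Rev. Lett. 82 (1999), 4224--4227.

\bibitem{IS} F. M. Izrailev, D. L. Shepelyansky, \emph{Quantum resonance for a rotator in a nonlinear periodic field}, Theoret. and Math. Phys. 43 (1980), 553--561.

\bibitem{Ko} S. Kotani, \emph{Ljapunov indices determine absolutely continuous spectra of stationary random one-dimensional Schr\"odinger operators}, in Stochastic Analysis, North-Holland, 1984, 225--247.

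\bibitem{Le} L. S. Levitov, \emph{Delocalization of vibrational modes caused by electric dipole interaction}, Phys. Rev. Lett. 64 (1990), 547--550.

\bibitem{Pe} V. V. Peller, \emph{Hankel operators and their applications}, Springer, 2003.

\bibitem{SW1} Y. Shi, L. Wen, \emph{Diagonalization in a quantum kicked rotor model with non-analytic potential}, J. Differential Equations 355 (2023), 334--368.

\bibitem{SW2} Y. Shi, L. Wen, \emph{All coupling Anderson localization in the quantum kicked rotor model}, arXiv:2611.18320 (2026).

\bibitem{SS} B. Simon, T. Spencer, \emph{Trace class perturbations and the absence of absolutely continuous spectra}, Comm. Math. Phys. 125 (1989), 113--125.

\bibitem{Th} D. J. Thouless, \emph{Maximum metallic resistance in thin wires}, Phys. Rev. Lett. 39 (1977), 1167--1169.

\bibitem{Ya} D. R. Yafaev, \emph{Mathematical scattering theory: general theory}, Amer. Math. Soc., 1992.

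\end{thebibliography}
\end{document}
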